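\documentclass{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Zp{{\Z_p}}
\def\Qp{{\Q_p}}
\def\Cp{{\C_p}}
\def\B{{\mathcal B}}
\def\M{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\T{{\mathcal T}}
\def\X{{\mathfrak X}}
\def\g{{\mathfrak g}}
\def\m{{\mathfrak m}}
\def\sltwo{{\mathfrak{sl}_2}}
\def\G{\Gamma}
\def\pihat{{\widehat{\pi}}}
\def\GL{{\mathrm{GL}}}
\def\SL{{\mathrm{SL}}}
\def\Sp{{\mathrm{Sp}}}

\newcommand\ad{\operatorname{ad}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Inn{\operatorname{Inn}}
\newcommand\Out{\operatorname{Out}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\tr{\operatorname{tr}}
\newcommand\rk{\operatorname{rk}}

\newtheorem{theorem}{Theorem}[section]
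\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On $p$-adic Lie groups acting on profinite surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $p$-adic Lie group of outer automorphisms of the pro-$p$ or profinite fundamental group of a closed surface of genus $g\geq 2$ is virtually solvable. This yields the profinite form of the Farb--Kaimanovich--Masur superrigidity theorem. As an application, we show that a family of smooth curves of genus $g$ over the good reduction, in characteristic $\ell>2g+1$, of an irreducible locally symmetric variety of higher rank has Jacobian isogenous to a constant one.
\end{abstract}

\maketitle

\section{Introduction}

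Let $\pi$ be the fundamental group of a closed oriented surface of genus $g\geq 2$, and let $\G_g\subset\Out(\pi)$ be the mapping class group. Fix a prime number $p$. Denote the profinite completion of $\pi$ by $\pihat$ and its pro-$p$ completion by $\Pi$. By the work of Kaimanovich and Masur \cite{KM} and of Farb and Masur \cite{FM}, every homomorphism from an irreducible lattice of higher rank to $\G_g$ has finite image. In particular, $\G_g\to\Sp_{2g}(\Z)$ does not virtually split, and irreducible locally symmetric varieties of higher rank carry no nonconstant families of curves (see Hain \cite{hain}).

In arithmetic geometry, the monodromy of a family of curves takes its values in $\Out(\pihat)$ or $\Out(\Pi)$. These groups are much larger than the closure of $\G_g$, and Teichm\"uller theory does not apply to them. The profinite counterpart of the superrigidity problem is to decide whether they contain semisimple $p$-adic or adelic groups. As far as we know, this has not been answered, even for the closure of $\G_g$. The closest earlier work we know is by Iijima \cite{iij}. He showed, under a hypothesis on the base field, that the image of the outer pro-$p$ Galois representation of a hyperbolic curve is not a $p$-adic Lie group, and he studied the same question for the universal monodromy representation. Our first result treats all closed subgroups.

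\begin{bigtheorem}\label{main}
Let $g\geq 2$ and let $p$ be a prime number. If a closed subgroup of $\Out(\Pi)$ or of $\Out(\pihat)$ is a $p$-adic Lie group, then it is virtually solvable.
\end{bigtheorem}

For example, the surjection $\widehat{\G}_g\to\Sp_{2g}(\Zp)$ factors through $\Out(\Pi)$, so it has no continuous section over any closed subgroup that is not virtually solvable. Solvable subgroups of $\G_g$ are virtually abelian \cite{BLM}, but in Theorem \ref{main} one cannot replace ``solvable'' by ``abelian'' (Remark \ref{sharp}). The theorem says nothing about subgroups of the congruence kernel of $\widehat{\G}_g$.

Our second result is the profinite superrigidity theorem. Denote the ring of finite adeles of $\Q$ by $\mathbb{A}_f$.

\begin{bigtheorem}\label{adelic}
Let $\mathbf{G}$ be a simply connected semisimple $\Q$-group and let $\mathcal{K}$ be a compact open subgroup of $\mathbf{G}(\mathbb{A}_f)$. If $g\geq 2$, then every continuous homomorphism $\mathcal{K}\to\Out(\pihat)$ has finite image.
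\end{bigtheorem}

By the congruence subgroup theorem \cite{BMS}, it follows that the finite-index subgroups of $\SL_n(\Z)$, $n\geq 3$, and of $\Sp_{2n}(\Z)$, $n\geq 2$, have only finite images in $\Out(\pihat)$.

A family of curves in positive characteristic need not lift to characteristic zero, so the discrete theorem gives no information about it. Our third result covers this case. By a \emph{higher rank lattice} we mean an irreducible lattice in a connected semisimple Lie group of real rank at least $2$, with finite center and no compact factors.

\begin{bigtheorem}\label{charl}
Let $g\geq 2$ and let $\ell>2g+1$ be a prime number. Let $\mathcal{Y}$ be the complement of a relative normal crossings divisor in a smooth proper scheme over $W(\overline{\F}_\ell)$ with geometrically connected fibers. Suppose that, for some embedding $W(\overline{\F}_\ell)\to\C$, the fundamental group of $\mathcal{Y}(\C)$ is a higher rank lattice. Then for every smooth proper family of curves of genus $g$ over $\mathcal{Y}\otimes\overline{\F}_\ell$, the Jacobian of the geometric generic fiber is isogenous to an abelian variety defined over $\overline{\F}_\ell$.
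\end{bigtheorem}

\section{A review of the unipotent case and an outline of the proof}

The automorphism group of the unipotent completion of $\pi$ over $\Qp$ is an extension of $\mathrm{GSp}_{2g}$ by a prounipotent group, and this extension splits by Levi's theorem. Thus $\Sp_{2g}(\Qp)$ does act on the unipotent completion, and an obstruction to an action on $\Pi$ has to use integrality. We find one by comparing the homology of the surface with that of its finite covers.

Suppose that a $p$-adic Lie group with simple Lie algebra $\g$ acts on $\Pi$ by outer automorphisms. Then $\g$ acts on the twisted homology $W_\chi$ for every character $\chi$ of finite order. A highest weight vector in $H^1(\Pi)$ for an $\sltwo$-triple $(e,h,f)$ determines a connected curve of characters that is fixed by $e$. In Section \ref{curves}, we use the weights of $h$ to compute the Jordan type of $e$ along this curve. The outcome is that $\tr(h^2\,|\,W_\chi)$ is strictly smaller at the nontrivial torsion points of the curve than at the origin. Highest weight vectors were used in a related way by Dimca and Papadima \cite{DP} to study jump loci with arithmetic symmetry.

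On the other hand, $\chi\mapsto\tr(h^2\,|\,W_\chi)$ is the Fourier transform of an invariant distribution on $H_1(\Pi,\Zp)$. In Section \ref{distribution}, we show that this distribution has order at most $2$ in the sense of Amice and V\'elu \cite{AV}. The estimate comes from taking logarithms of high powers of an automorphism, as in Sen's theory \cite{sen}. Such a distribution vanishes wherever the orbits have dimension at least $3$. This forces the traces to agree, unless $\g=\sltwo(\Qp)$.

For $\sltwo(\Qp)$, we show in Section \ref{split} that $\g$ has an invariant vector in the homology of some cover, and that this contradicts the semicontinuity of the rank of $e$. Finally, we pass from $\Pi$ to $\pihat$ by profinite Smith theory.

\section{Pro-$p$ surface groups}\label{prelim}

Set $H=H_1(\Pi,\Zp)$ and $V=H\otimes\Qp$. Subgroups of profinite groups are understood to be closed, and homomorphisms between them to be continuous.

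We use the following standard facts. The group $\Pi$ is torsion free, and its open subgroups are again pro-$p$ surface groups of genus at least $2$. The groups $\pi$, $\pihat$ and $\Pi$ have the same cohomology with coefficients in a finite $p$-primary $\Pi$-module. The centralizer in $\Pi$ of an open subgroup is trivial \cite[Prop.~1.4]{MT}. Hence an automorphism $\alpha$ that is the identity on an open normal subgroup is trivial, because each $x^{-1}\alpha(x)$ centralizes that subgroup.

\subsection{The Johnson filtration}
Let $\gamma_\bullet$ be the lower central series of $\Pi$ and set $L_c=\gamma_c/\gamma_{c+1}$. By Labute \cite{lab}, $L=\bigoplus L_c$ is torsion free and is the quotient of the free Lie algebra on $H$ by the ideal generated by $\omega=\sum a_i\wedge b_i$. The center of $L\otimes\F_p$ is trivial. Indeed, the words that do not contain $a_1b_1$ form a basis of its enveloping algebra, and in this basis one sees that only scalars commute with both $a_2$ and $b_2$.

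Let $A_c$ be the group of automorphisms of $\Pi$ that are trivial modulo $\gamma_{c+1}$, and let $O_c$ be its image in $\Out(\Pi)$. Then $O_1$ is the kernel of $\Out(\Pi)\to\GL(H)$, and $\bigcap O_c=1$ by compactness. As $L$ has trivial center, $A_c\cap\Inn(\Pi)$ consists of the conjugations by $\gamma_c$. The Johnson homomorphism therefore gives an injection
\begin{equation}\label{johnson}
O_c/O_{c+1}\hookrightarrow\Hom(H,L_{c+1})/\ad(L_c).
\end{equation}
The target is torsion free, since $\ad$ is injective modulo $p$ (cf.~\cite{asada}). Induction on $c$ gives the following.

\begin{lemma}\label{torelli}
A subgroup of $O_1$ with finite abelianization is trivial. \qed
\end{lemma}

\subsection{The Alexander module}
Let $\Lambda=\Zp[[H]]$, with maximal ideal $\m$ and augmentation ideal $I$. Write $[x]\in\Lambda$ for the image of an element $x$ of $\Pi$ or $H$. The cellular chains of the surface give a complex
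$$D_\bullet=(\Lambda\to\Lambda^{2g}\to\Lambda).$$
It is obtained by base change from the minimal free resolution of $\Zp$ over $\Zp[[\Pi]]$, and its first homology is $B=\Pi'/\Pi''$. The entries of each of the two differentials generate $I$. So, away from the zero locus of $I$, the module $B$ is locally free of rank $2g-2$ and the formation of $H_1(D_\bullet)$ commutes with base change.

We have $B/IB=L_2=(\bigwedge^2H)/\omega$. Writing $(x,y)\in B$ for the class of $xyx^{-1}y^{-1}$, we also have the Jacobi relation
\begin{equation}\label{jacobi}
([x]-1)(y,z)+([y]-1)(z,x)+([z]-1)(x,y)=0.
\end{equation}

\section{Lie algebra actions on twisted homology}\label{actions}

Until the end of Section \ref{split}, we fix an extension of profinite groups
\begin{equation}\label{ext}
1\to\Pi\to E\to U\to 1,
\end{equation}
where $U$ is a compact $p$-adic Lie group whose Lie algebra $\g$ is simple over $\Qp$. Our goal is to show that $\g$ acts trivially on $V$.

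\subsection{Finite covers}
Let $N\subset\Pi$ be an open subgroup. Its normalizer $E_N$ is open in $E$, and $E_N/N$ is a compact $p$-adic Lie group with Lie algebra $\g$. Thus $N$ sits in an extension of the same kind as \eqref{ext}, and $\g$ acts on $V_N=H_1(N,\Qp)$. The surjection $V_N\to V$ is equivariant. If $N$ is normal in $\Pi$, then $\g$ commutes with $\Pi/N$, since this finite group is centralized by an open subgroup of $E_N/N$.

For a character $\chi:H\to\C_p^\times$ of finite order, define the $\g$-module
$$W_\chi=V_N\otimes_{\Lambda,\chi}\Cp=H_1(D_\bullet\otimes_{\Lambda,\chi}\Cp),$$
where $N$ is any open subgroup with $\Pi'\subset N\subset\ker\chi$. We have $W_1=V\otimes\Cp$, and $W_\chi=B\otimes_{\Lambda,\chi}\Cp$ when $\chi\neq1$. For $N\supset\Pi'$, the module $V_N\otimes\Cp$ is the direct sum of the $W_\chi$ over the characters of $\Pi/N$.

Since $\g$ is perfect, it annihilates $\omega\in\bigwedge^2V$. Contraction with $\omega$ is an equivariant isomorphism $V^\ast\to V$, $\xi\mapsto\xi^\vee$, and $\langle\xi^\vee,v\rangle=\xi(v)$ defines an invariant symplectic form on $V$.

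\subsection{The character variety}
The Lie algebra of $E/\Pi'$ is an extension of $\g$ by $V$. By Levi's theorem, there is a subgroup $S\subset E/\Pi'$ whose Lie algebra maps isomorphically onto $\g$. It acts on $H$ and $\Lambda$, and semilinearly on $B$.

Let $\T$ be the rigid analytic open polydisc over $\Cp$ that parametrizes the continuous characters of $H$. Let $\B$ be the coherent sheaf on $\T$ associated to $B$. The functions $\lambda_x=\log[x]$, $x\in H$, extend linearly to functions $\lambda_v$, $v\in V\otimes\Cp$.

\begin{lemma}\label{nabla}
The action of $S$ differentiates to an action $X\mapsto\nabla_X$ of $\g\otimes\Cp$ on $\B$. It satisfies $\nabla_X(\varphi b)=\partial_X(\varphi)b+\varphi\nabla_Xb$, where $\partial_X$ is the vector field on $\T$ with
$$\partial_X[x]=\lambda_{Xx}\,[x]\qquad(x\in H).$$
At a character $\chi\neq1$ of finite order, the induced action on the fiber is the action on $W_\chi$. At the trivial character, it is the action on $(\bigwedge^2V/\omega)\otimes\Cp$.
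\end{lemma}

\begin{proof}
Let $\T_r$ be a closed polydisc of radius $r<1$ centered at the trivial character. Elements of $\m^n$ have norm at most $\max(r,1/p)^n$ on $\T_r$. For each $n$, an open subgroup of $S$ acts trivially on the finite groups $\Lambda/\m^n$ and $B/\m^nB$. It follows that the actions of $S$ on the Banach spaces $\cO(\T_r)$ and $\B(\T_r)$ are continuous for the operator norm. They are therefore analytic \cite[III, \S8, Thm.~1]{bou}, and we may differentiate them. The formula for $\partial_X$ is the derivative of $[\exp(tX)x]$ at $t=0$.

A character of finite order is fixed by an open subgroup of $S$. The identifications of the fibers are equivariant for this subgroup, which gives the last two assertions.
\end{proof}

\section{The curve of a highest weight vector}\label{curves}

Let $K\subset\Cp$ be a finite extension of $\Qp$. We need the following result of Schneider and Teitelbaum. It is elementary when $K=\Qp$.

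\begin{theorem}[{\cite[\S3]{ST}}]
The locally $K$-analytic characters $\cO_K\to\C_p^\times$, which include all characters of finite order, are parametrized by an open unit disc $\X$ over $\Cp$. The value of a character at $a\in\cO_K$ is given by a power series $[a]\in\cO_{\Cp}[[z]]$. We have $[a]=\exp(as)$, where $s$ is a nonzero multiple of the logarithm of a Lubin--Tate group.
\end{theorem}

The function $s$ is a local parameter at the origin, and $\partial=d/ds$ is a vector field on $\X$ with $\partial[a]=a[a]$.

Let $\xi:H\to\cO_K$ be a nonzero homomorphism, regarded as a vector in $V^\ast\otimes K$. It defines a morphism
$$\iota:\X\to\T,\qquad\zeta\mapsto\zeta\circ\xi,$$
with $\iota^\ast\lambda_v=\xi(v)s$. Let $\M_\xi$ be the quotient of $\iota^\ast\B$ by its torsion subsheaf. It is a vector bundle of rank $2g-2$, and it agrees with $\iota^\ast\B$ wherever $\zeta\circ\xi\neq1$.

Suppose that $X\in\g\otimes K$ satisfies $X\xi=\mu\xi$. Then $\xi(Xx)=-\mu\xi(x)$, and so $\iota^\ast\circ\partial_X=-\mu s\partial\circ\iota^\ast$. Hence $\nabla_X$ induces an operator on $\M_\xi$, again denoted by $X$, which satisfies the Leibniz rule for the vector field $-\mu s\partial$. This operator is $\cO_\X$-linear when $\mu=0$.

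\begin{lemma}\label{fiber}
The fiber of $\M_\xi$ at the origin is isomorphic to
$$M_\xi:=\ker(\xi:V\otimes\Cp\to\Cp)/\Cp\,\xi^\vee.$$
If $X\xi=\mu\xi$, then $X$ acts on this fiber as $X-\mu$ acts on $M_\xi$.
\end{lemma}

\begin{proof}
The fiber is a quotient of $(\bigwedge^2V/\omega)\otimes\Cp$. We have $\iota^\ast([x]-1)\equiv\xi(x)s$ modulo $s^2$. As $\M_\xi$ is torsion free, we may divide \eqref{jacobi} by $s$. This shows that
$$\xi(x)\,y\wedge z+\xi(y)\,z\wedge x+\xi(z)\,x\wedge y$$
vanishes in the fiber. These vectors span $\bigwedge^2\ker\xi$. That subspace is the kernel of the contraction $\kappa(x\wedge y)=\xi(x)y-\xi(y)x$, which has image $\ker\xi$ and takes $\omega$ to $\xi^\vee$. So the fiber is a quotient of $M_\xi$, and both have dimension $2g-2$. Finally, $\kappa(Xw)=(X-\mu)\kappa(w)$.
\end{proof}

\subsection{Jordan types}
Let $(e,h,f)$ be an $\sltwo$-triple in $\g\otimes K$, and suppose that
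\begin{equation}\label{highest}
e\xi=0,\qquad h\xi=m\xi,\qquad m\geq1.
\end{equation}
The vector $\xi^\vee$ generates an irreducible $\sltwo$-submodule $J\subset V\otimes K$ of dimension $m+1$. It is either nondegenerate or totally isotropic.

The space $M_\xi$ is graded by the weights of $h$ and is a direct sum of graded Jordan blocks for $e$. Define the \emph{center} of a block to be the average of its weights.

\begin{lemma}\label{blocks}
The blocks of $M_\xi$ are obtained from those of $V$ as follows.
\begin{enumerate}
\item If $J$ is nondegenerate, one block of size $m+1$ is replaced by a block of size $m-1$ and center $0$. This block is empty if $m=1$.
\item If $J$ is isotropic, two blocks of size $m+1$ are replaced by two blocks of size $m$, with centers $-1$ and $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $V\otimes K=J\oplus J^\perp$, and passing to $M_\xi$ removes the highest and the lowest weight of $J$. In the second case, choose an irreducible submodule $J'$ that pairs perfectly with $J$. Then $V\otimes K=J\oplus J'\oplus(J\oplus J')^\perp$, and passing to $M_\xi$ removes the highest weight of $J$ and the lowest weight of $J'$.
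\end{proof}

\begin{proposition}\label{jordan}
Assume \eqref{highest}. Then $e$ is a nilpotent endomorphism of $\M_\xi$, and its generic Jordan type equals its Jordan type on $M_\xi$.
\end{proposition}

\begin{proof}
Since $\X$ is a disc, it suffices to consider the completion $\widehat{\M}$ of $\M_\xi$ at the origin. This is a free $\Cp[[s]]$-module. The operator $h$ acts on each $\widehat{\M}/s^n\widehat{\M}$, and multiplication by $s$ lowers its generalized eigenvalues by $m$. Thus each generalized eigenspace stabilizes as $n\to\infty$, and we can lift a homogeneous basis of $M_\xi$ to a basis of $\widehat{\M}$ consisting of generalized eigenvectors.

As $[h,e]=2e$, the matrix of $e$ in this basis has the form
\begin{equation}\label{expansion}
e_0+se_1+s^2e_2+\cdots,
\end{equation}
where $e_0$ is the action of $e$ on $M_\xi$ and $e_j\in\End(M_\xi)$ has weight $2+jm$.

Let $J_1$ and $J_2$ be blocks of $M_\xi$ with centers $c_1$ and $c_2$. Then $\Hom(J_1,J_2)$, with the operator $\ad e_0$, is an $\sltwo$-module whose grading has been shifted by $c_2-c_1$. By Lemma \ref{blocks}, $c_2-c_1\leq2$. In an $\sltwo$-module, every vector of positive weight is in the image of $e$. Hence every element of $\End(M_\xi)$ of weight at least $3$ is in the image of $\ad e_0$.

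Suppose that $j\geq1$ is minimal with $e_j\neq0$. Write $e_j=[e_0,y]$ with $y$ of weight $jm$. Conjugation by $1+s^jy$ preserves the form \eqref{expansion} and removes the term $s^je_j$. The weights of $\End(M_\xi)$ are bounded, so after finitely many steps the matrix becomes $e_0$.
\end{proof}

For a character $\chi$ of finite order, set
$$\beta(\chi)=\tr(h^2\,|\,W_\chi)\in\Z.$$

\begin{corollary}\label{drop}
Assume \eqref{highest}. Let $\zeta\in\X$ have finite order, and suppose that $\chi=\zeta\circ\xi$ is nontrivial. Then $\rk(e\,|\,W_\chi)<\rk(e\,|\,W_1)$ and $\beta(\chi)<\beta(1)$.
\end{corollary}

\begin{proof}
The rank of $e^j$ on a fiber of $\M_\xi$ is at most its generic rank. So Proposition \ref{jordan} and Lemma \ref{blocks} give
$$\rk(e^j\,|\,W_\chi)\leq\rk(e^j\,|\,M_\xi)\leq\rk(e^j\,|\,W_1)\qquad(j\geq1),$$
and the second inequality is strict for $j=1$. On any $\sltwo$-module we have $\tr(h^2)=\sum_{j\geq1}2j\rk(e^j)$, since both sides equal $(d^3-d)/3$ on the irreducible module of dimension $d$.
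\end{proof}

\section{The trace distribution}\label{distribution}

Keep the triple $(e,h,f)$. For each $k\geq0$, there is a unique $\tau_k\in\Cp[H/p^kH]$ such that $\chi(\tau_k)=\beta(\chi)$ for all characters $\chi$ of $H/p^kH$. These elements are compatible, so their coefficients define a finitely additive function $\tau$ on the compact open subsets of $H$. By construction,
$$\beta(\chi)=\int_H\chi\,d\tau.$$

\begin{proposition}\label{order two}
There is a constant $c$ such that $\tau(a+p^kH)\in p^{-2k-c}\cO_K$ for all $a\in H$ and $k\geq0$.
\end{proposition}

\begin{proof}
By polarization, $\beta$ is a $K$-linear combination of finitely many functions $\chi\mapsto\tr(X^2\,|\,W_\chi)$ with $X\in\g$. It suffices to prove the estimate for one such function, and we may replace $X$ by a nonzero multiple. So suppose that $X$ is the logarithm of the image in $U$ of an element $u\in E$.

Conjugation by $u$ lifts to a semilinear chain map of the minimal resolution of $\Zp$ over $\Zp[[\Pi]]$. By minimality, this chain map is an automorphism. It induces a semilinear automorphism $\phi$ of $D_\bullet$. Replacing $u$ and $\phi$ by a common power, we may assume that $u$ acts trivially on $H/pH$ and that $\phi$ is the identity on $D_\bullet/\m D_\bullet$.

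Then $\phi-1$ raises the $\m$-adic filtration of $D_\bullet/pD_\bullet$ by at least one. Hence $\phi^{p^j}-1=(\phi-1)^{p^j}$ raises it by at least $p^j$. Set $\Lambda_k=\Zp[H/p^kH]$, and note that $\m^{2gp^k}$ maps to zero in $\Lambda_k/p\Lambda_k$. Choose $b$ with $p^{b-1}\geq2g$. The automorphism $\phi^{p^{k+b-1}}$ of $D_\bullet\otimes\Lambda_k$ is $\Lambda_k$-linear and congruent to $1$ modulo $p$. Its $p$th power is congruent to $1$ modulo $p^2$. Therefore
$$\Theta_k=\log\bigl(\phi^{p^{k+b}}\bigr)$$
is an endomorphism of the complex $D_\bullet\otimes\Lambda_k$ of free $\Lambda_k$-modules.

Let $N$ be the kernel of $\Pi\to H/p^kH$. Then $\Theta_k$ induces $p^{k+b}X$ on each $H_i(N,\Qp)$. This is zero for $i=0,2$, as these spaces are one-dimensional and $\g$ is perfect. By the Hopf trace formula, each character $\chi$ of $H/p^kH$ takes the element
$$\sum_i(-1)^{i+1}\tr_{\Lambda_k}(\Theta_k^2\,|\,D_i\otimes\Lambda_k)\in\Lambda_k$$
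to $p^{2k+2b}\tr(X^2\,|\,W_\chi)$. This is the required estimate.
\end{proof}

\begin{lemma}\label{invariance}
The distribution $\tau$ is invariant under an open subgroup of $S\times\Z_p^\times$, where $\Z_p^\times$ acts on $H$ by scalars.
\end{lemma}

\begin{proof}
An element $u\in S$ gives an isomorphism $W_\chi\to W_{\chi\circ u^{-1}}$ that intertwines $X$ with $\Ad(u)X$. An open subgroup of $S$ preserves every invariant bilinear form on $\g$, and hence it preserves $\beta$.

An element $\sigma\in\Gal(\overline{K}/K)$ gives a semilinear isomorphism $W_\chi\to W_{\sigma\circ\chi}$ that commutes with $h$. Since $\beta$ takes integer values, $\beta(\sigma\circ\chi)=\beta(\chi)$. The cyclotomic character of $K$ has open image in $\Z_p^\times$, and the result follows.
\end{proof}

\begin{proposition}\label{constant}
Suppose that $\g$ is not isomorphic to $\sltwo(\Qp)$. If a character $\chi$ of finite order is trivial on $H\cap V^\g$, then $\beta(\chi)=\beta(1)$.
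\end{proposition}

\begin{proof}
First, $\g$ has no subalgebra of codimension one. Over $\overline{\Q}_p$, such a subalgebra is the preimage of a Borel subalgebra under the projection onto a factor $\sltwo$. The largest ideal contained in it is defined over $\Qp$ and so is zero. Thus $\g$ would be a form of $\sltwo$ with a rational Borel subalgebra, that is, $\sltwo(\Qp)$.

Let $a\in H\setminus V^\g$. The stabilizer of the line $\Qp a$ is a proper subalgebra of $\g$, so it has codimension at least $2$. Hence $\g a+\Qp a$ has dimension at least $3$. Choose $Y_1,Y_2,Y_3$ in the Lie algebra of $S\times\Z_p^\times$ such that the $Y_ia$ are linearly independent. There is $\delta>0$ such that
$$\Bigl|\exp\Bigl(\sum y_iY_i\Bigr)a'-\exp\Bigl(\sum y_i'Y_i\Bigr)a'\Bigr|\geq\delta\,|y-y'|$$
for all $a'$ near $a$ and all sufficiently small $y,y'\in\Z_p^3$.

Now let $\Omega$ be a compact open subset of $H\setminus V^\g$. Choose an open pro-$p$ subgroup $P\subset S\times\Z_p^\times$ that preserves $\Omega$ and $\tau$. By the inequality above and compactness, there is a constant $c'$ such that every $P$-orbit in the image of $\Omega$ in $H/p^kH$ has at least $p^{3k-c'}$ elements. The size of each orbit is a power of $p$. For large $k$, the set $\Omega$ is a union of cosets of $p^kH$. Summing over orbits and using Proposition \ref{order two}, we get $\tau(\Omega)\in p^{k-c-c'}\cO_K$ for all large $k$. Thus $\tau(\Omega)=0$.

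The function $\chi-1$ is locally constant and vanishes on $H\cap V^\g$. Hence $\beta(\chi)-\beta(1)=\int(\chi-1)\,d\tau=0$.
\end{proof}

\begin{corollary}\label{nonsplit}
If $\g$ is not isomorphic to $\sltwo(\Qp)$, then $\g$ acts trivially on $V$.
\end{corollary}

\begin{proof}
Otherwise $\g$ acts faithfully. Choose $K$ such that $\g\otimes K$ contains an $\sltwo$-triple. This triple acts nontrivially on $V^\ast\otimes K$, so there is a nonzero $\xi:H\to\cO_K$ satisfying \eqref{highest}. Since $m\geq1$, it vanishes on $V^\g$. Choose $\zeta$ of finite order with $\chi=\zeta\circ\xi\neq1$. Then Corollary \ref{drop} contradicts Proposition \ref{constant}.
\end{proof}

\section{The Lie algebra $\sltwo(\Qp)$}\label{split}

In this section $\g=\sltwo(\Qp)$, with standard basis $e,h,f$, and $K=\Qp$. Thus $\X$ is the disc of all characters of $\Zp$. Set $R=\Zp[[\Zp]][1/p]$. By the Weierstrass preparation theorem, $R$ is a principal ideal domain whose nonzero elements have finitely many zeros in $\X$.

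\begin{lemma}\label{generic}
Suppose that $\xi:H\to\Zp$ satisfies \eqref{highest}. For large $c$, the element $u=\exp(p^ce)\in S$ acts unipotently on $\M_\xi$. For all but finitely many $\zeta$ of finite order, $e$ has the same Jordan type on $W_{\zeta\circ\xi}$ as on $M_\xi$.
\end{lemma}

\begin{proof}
For large $c$, the element $u$ fixes $\xi$. It therefore acts linearly on the torsion-free quotient $M$ of $B\otimes_{\Lambda,\xi}R$. This is a free $R$-module whose associated vector bundle is $\M_\xi$. For large $c$, the action of $u$ on a given closed subdisc is the exponential of the nilpotent operator $p^ce$. Hence $u$ is unipotent on $M$, and $p^ce=\log u$ on all of $\X$. So $e$ is given by a matrix over $R$, and the nonzero minors of its powers have only finitely many zeros. Now apply Proposition \ref{jordan}.
\end{proof}

\begin{proposition}\label{invariants exist}
There is an open subgroup $N\subset\Pi$ with $V_N^\g\neq0$.
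\end{proposition}

\begin{proof}
Suppose not. Let $m\geq1$ be the least highest weight that occurs in any $V_N$. Replacing $\Pi$ by an open subgroup, we may assume that it occurs in $V$. By Lemma \ref{generic}, if $\xi$ is a highest weight vector and $M_\xi$ has a block of size $d\geq1$, then the irreducible module of dimension $d$ occurs in infinitely many $W_\chi$. It then occurs with arbitrarily large multiplicity in suitable $V_N$.

If $m\geq2$, take $\xi$ of weight $m$. Lemma \ref{blocks} gives a nonempty block of size at most $m$, contradicting the choice of $m$. So $m=1$. Moreover, case (2) of Lemma \ref{blocks} cannot occur in weight $1$, either for $\Pi$ or for an open subgroup, since it would give a block of size $1$.

We claim that some $M_\xi$ has a block of size $2$. If $V$ has at least two blocks of size $2$, take $\xi$ of weight $1$; this removes only one of them. If $V$ has exactly one, then there is a highest weight vector $\xi$ of weight at least $2$, because $\dim V\geq4$. For this $\xi$, the block of size $2$ is unchanged. This proves the claim.

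It follows that the two-dimensional module occurs at least five times in some $V_N$. The quadratic form $x\mapsto\langle x,fx\rangle$ on the highest weight vectors of weight $1$ in $V_N$ then has at least five variables, so it has a nontrivial zero over $\Qp$. Such a zero generates an isotropic submodule. This is case (2) in weight $1$, a contradiction.
\end{proof}

\begin{proposition}\label{no invariants}
If $V^\g\neq0$, then $\g$ acts trivially on $V$.
\end{proposition}

\begin{proof}
Suppose that $r=\rk(e\,|\,V)$ is positive. Choose nonzero $\xi,\eta:H\to\Zp$ such that $\xi$ satisfies \eqref{highest} and $\eta$ is $\g$-invariant. Consider the characters
$$\chi_{\zeta,\psi}=(\zeta\circ\xi)(\psi\circ\eta),\qquad(\zeta,\psi)\in\X\times\X.$$
As $\xi$ and $\eta$ are linearly independent, only finitely many pairs give the trivial character. Take $u=\exp(p^ce)$ as in Lemma \ref{generic}, with $c$ so large that $u$ also fixes $\eta$.

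Fix $\zeta$ of finite order, and let $\mathcal{N}_\zeta$ be the pullback of $\B$ along $\psi\mapsto\chi_{\zeta,\psi}$, modulo torsion. All the vector fields $\partial_X$ vanish along this curve, so $\g$ acts linearly on $\mathcal{N}_\zeta$. The coefficients of the characteristic polynomial of $h$ are analytic functions that take finitely many values, so they are constant. Thus the fibers of $\mathcal{N}_\zeta$ are mutually isomorphic $\g$-modules. On each closed subdisc, some power $u^n$ equals $\exp(np^ce)$. So the characteristic polynomial of $u$ is constant for the same reason.

Suppose that $\zeta\circ\xi\neq1$. On the fiber of $\mathcal{N}_\zeta$ at $\psi=1$, the element $u$ is unipotent by Lemma \ref{generic}, and $e$ has rank less than $r$ by Corollary \ref{drop}. Hence $u=\exp(p^ce)$ on every fiber, and
\begin{equation}\label{small rank}
\rk(u-1)<r\quad\text{on every fiber of }\mathcal{N}_\zeta.
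\end{equation}

For $\zeta=1$ we have $\mathcal{N}_1=\M_\eta$. By Lemma \ref{fiber}, its fiber at the origin is obtained from $V\otimes\Cp$ by removing two trivial summands. So on every fiber of $\mathcal{N}_1$ we have, for suitable $n$,
\begin{equation}\label{large rank}
\rk(u-1)\geq\rk(u^n-1)=\rk(e)=r.
\end{equation}

Let $R_2=\Zp[[\Z_p^2]][1/p]$, regarded as a $\Lambda$-algebra by means of $(\xi,\eta)$. The element $u$ acts linearly on $B\otimes_\Lambda R_2$. This module is locally free on the complement in $\Spec R_2$ of the zero locus of $I$, and on this open set the condition $\rk(u-1)<r$ is closed. The pairs $(\zeta,\psi)$ of finite order with $\zeta$ outside any given finite set are Zariski dense, by the Weierstrass preparation theorem in each variable. So \eqref{small rank} implies that $\rk(u-1)<r$ whenever $\chi_{\zeta,\psi}\neq1$. This contradicts \eqref{large rank}.
\end{proof}

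\begin{corollary}\label{trivial action}
For every extension \eqref{ext} with $\g$ simple, $\g$ acts trivially on $V$.
\end{corollary}

\begin{proof}
By Corollary \ref{nonsplit}, we may assume that $\g=\sltwo(\Qp)$. Apply Proposition \ref{no invariants} to the subgroup $N$ of Proposition \ref{invariants exist}, and use the surjection $V_N\to V$.
\end{proof}

\section{Lie subgroups of $\Out(\Pi)$ and $\Out(\pihat)$}

\begin{proof}[Proof of Theorem \ref{main} for $\Out(\Pi)$]
By Levi's theorem, a compact $p$-adic Lie group that is not virtually solvable has a subgroup $U$ with simple Lie algebra. Suppose that $U\subset\Out(\Pi)$. Its preimage in $\Aut(\Pi)$ is an extension \eqref{ext}. By Corollary \ref{trivial action}, an open subgroup of $U$ lies in $O_1$. This subgroup has finite abelianization, so it is trivial by Lemma \ref{torelli}. This is a contradiction.
\end{proof}

To pass to $\pihat$, we use Scheiderer's profinite version of a theorem of Brown.

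\begin{theorem}[{\cite{sch1}; see also \cite{sch2}}]\label{brown}
Let $G$ be a profinite group of virtual $p$-cohomological dimension $d<\infty$ that does not contain $(\Z/p)^2$. If $n>d$, then the restriction map
$$H^n(G,\F_p)\to\prod_{C}H^n(N_G(C),\F_p)$$
is injective, where $C$ runs over the subgroups of order $p$.
\end{theorem}

Denote the maximal pro-$p$ quotient of a profinite group $N$ by $N^{(p)}$.

\begin{proposition}\label{smith}
Let $P\subset\Out(\pihat)$ be a pro-$p$ subgroup with preimage $E\subset\Aut(\pihat)$. Suppose that $P$ has trivial image in $\Out(\Pi)$, and that $E$ has finite image in $\Out(N^{(p)})$ for every open characteristic subgroup $N\subset\pihat$. Then $P=1$.
\end{proposition}

\begin{proof}
The first hypothesis gives a homomorphism $\rho:E\to\Inn(\Pi)=\Pi$ that extends the projection $\pihat\to\Pi$. Fix $N$, and let $\overline{\pi}\subset\overline{E}$ be the images of $\pihat$ and $E$ in $\Aut(N^{(p)})$. By the second hypothesis, $\overline{E}/\overline{\pi}$ is a finite $p$-group. If $\alpha\in E$ acts trivially on $N^{(p)}$, then $\rho(\alpha)$ centralizes the open subgroup $\rho(N)$. So $\rho$ factors through $\overline{E}$.

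The group $N^{(p)}$ has trivial center, and $\pihat/N$ acts faithfully on its abelianization. Hence $\overline{\pi}$ is an extension of $\pihat/N$ by $N^{(p)}$. By the Hochschild--Serre spectral sequence, $\overline{\pi}$ has the same cohomology as $\pihat$ with coefficients in a finite $p$-primary $\overline{\pi}$-module. Thus it has $p$-cohomological dimension $2$, and $H^2(\overline{\pi},\F_p)=\F_p$. The generator restricts to zero on every open subgroup of index divisible by $p$. As $\overline{\pi}$ is virtually pro-$p$, it also restricts to zero on every subgroup that is not open.

Suppose that $\overline{E}\neq\overline{\pi}$, and choose $G\subset\overline{E}$ containing $\overline{\pi}$ with index $p$. Let $w\in H^2(G,\F_p)$ be the pullback under $\rho$ of a generator of $H^2(\Pi,\F_p)$. It restricts to a generator on $\overline{\pi}$. Let $t\in H^2(G,\F_p)$ be the inflation of a generator of $H^2(G/\overline{\pi},\F_p)$. The product $wt$ is represented by a nonzero element of
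$$E_2^{2,2}=H^2(G/\overline{\pi},H^2(\overline{\pi},\F_p)).$$
No nonzero differential lands in the top row of the spectral sequence, so $wt\neq0$.

Since $\overline{\pi}$ has no $p$-torsion, Theorem \ref{brown} applies to $G$. It gives a subgroup $C$ of order $p$ such that $wt$, and hence $w$, is nonzero on $N_G(C)$. We have $N_G(C)=C\times Z$, where $Z$ is the centralizer of $C$ in $\overline{\pi}$. As $\Pi$ is torsion free, $\rho(C)=1$. So $w$ is nonzero on $Z$, and $Z$ is open. Then $C$ acts trivially on an open subgroup of $N^{(p)}$, and hence on $N^{(p)}$. This is absurd, as $C\subset\Aut(N^{(p)})$.

Therefore $\overline{E}=\overline{\pi}$. Every element of $E$ thus induces an inner automorphism of $\overline{\pi}$, and so of $\pihat/N$. This holds for every $N$, and compactness gives $E=\Inn(\pihat)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $\Out(\pihat)$]
If the assertion fails, then $\Out(\pihat)$ contains a pro-$p$ Lie group $P$ with simple Lie algebra $\g$. Let $E$ be its preimage in $\Aut(\pihat)$. For each open characteristic subgroup $N\subset\pihat$, the quotient $E/N$ is a $p$-adic Lie group with Lie algebra $\g$. Its image in $\Out(N^{(p)})$ has Lie algebra $0$ or $\g$, and so it is finite by the case already proved. After shrinking $P$, we may also assume that its image in $\Out(\Pi)$ is trivial. Proposition \ref{smith} gives $P=1$, a contradiction.
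\end{proof}

\begin{remark}\label{sharp}
Consider a curve of genus $g$ over $\Q((t))$ whose stable reduction has a nonseparating node. The absolute Galois group $\widehat{\Z}(1)\rtimes G_\Q$ contains a subgroup $\Zp(1)\rtimes\Zp$ on which the $p$-adic cyclotomic character has infinite image. By the Picard--Lefschetz formula, the image of this subgroup in $\GL(H)$ is not virtually abelian. Its images in $\Out(\Pi)$ and $\Out(\pihat)$ are therefore $p$-adic Lie groups that are not virtually abelian.
\end{remark}

\begin{proof}[Proof of Theorem \ref{adelic}]
We first show that $\Out(\pihat)$ has no element of order $p$ when $p>2g+1$. Such an element acts trivially on $H$, since $\GL_{2g}(\Zp)$ has no $p$-torsion. It is then trivial in $\Out(\Pi)$ by Lemma \ref{torelli}, and so it is trivial by Proposition \ref{smith}.

We may assume that $\mathcal{K}=\prod_p\mathcal{K}_p$, where $\mathcal{K}_p$ is compact open in $\mathbf{G}(\Qp)$ and equals $\mathbf{G}(\Zp)$ for almost all $p$. The image of $\mathcal{K}_p$ is a $p$-adic Lie group with semisimple Lie algebra, so it is finite by Theorem \ref{main}. Since $\mathbf{G}$ is simply connected, $\mathbf{G}(\F_p)$ is generated by its unipotent elements for almost all $p$ \cite[12.4]{ste}. So, for almost all $p$, the group $\mathcal{K}_p$ is generated by its pro-$p$ subgroups, and its image is trivial by the first paragraph. The kernel is closed, so it is open in $\mathcal{K}$.
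\end{proof}

\section{Lattices and families of curves in positive characteristic}

By a theorem of Margulis \cite[IX.6.15]{mar}, the image of a higher rank lattice under a linear representation in characteristic zero has semisimple (possibly finite or disconnected) Zariski closure. The next result needs only this, and not the congruence subgroup property.

\begin{proposition}\label{lattice}
Every homomorphism from a higher rank lattice $\G$ to $\Out(\Pi)$ has finite image.
\end{proposition}

\begin{proof}
Let $U$ be the closure of the image. We claim that $U\cap O_1=1$. Otherwise, there are $c\geq1$ and $u\in U$ with $u\in O_c\setminus O_{c+1}$. Let $\mathbf{O}$ be the group of outer automorphisms of the unipotent completion of $\Pi/\gamma_{c+2}$ over $\Qp$. It is a linear algebraic group, and the kernel of $\mathbf{O}\to\GL(V)$ is unipotent. This kernel has its own Johnson filtration, whose $c$th quotient embeds in the target of \eqref{johnson} tensored with $\Qp$. That target is torsion free, so the image of $u$ in $\mathbf{O}$ is nontrivial. The Zariski closure of the image of $\G$ in $\mathbf{O}$ contains this element, and so it has a nontrivial unipotent normal subgroup. This contradicts Margulis' theorem, and the claim follows.

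Thus $U$ embeds in $\GL(H)$ and is a $p$-adic Lie group. By Theorem \ref{main}, it is virtually solvable. Its Zariski closure in $\GL(V)$ is also semisimple, so $U$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{charl}]
Set $Y=\mathcal{Y}\otimes\overline{\F}_\ell$ and $\G=\pi_1(\mathcal{Y}(\C))$. Choose a prime $p$ that is a primitive root modulo $\ell$. A smooth proper family of curves of genus $g$ over $Y$ has an outer monodromy representation $\pi_1(Y)\to\Out(\Pi)$ \cite[Exp.~XIII]{sga}.

The kernel of $\Out(\Pi)\to\GL_{2g}(\F_p)$ is a pro-$p$ group. Since $\ell-1>2g$, the order of $\GL_{2g}(\F_p)$ is prime to $\ell$. So the monodromy factors through the maximal prime-to-$\ell$ quotient of $\pi_1(Y)$. By the specialization theorem \cite[Exp.~XIII]{sga}, this quotient is the prime-to-$\ell$ completion of $\G$. Proposition \ref{lattice} now shows that the monodromy is finite.

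Consequently, all the $p$-power torsion points of the generic Jacobian are rational over one finite extension of the function field of $Y$. An abelian variety with this property is geometrically isogenous to one defined over the constant field \cite{gro}, \cite[Thm.~2.1]{oort}.
\end{proof}

\end{document}
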